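\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\tL}{\mathtt{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
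\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}

\title[Completeness of closed affine manifolds]{Affine parabolic spaces and completeness of closed affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The purpose of this article is to extend Carri\`ere's completeness theorem from real to complex and quaternionic affine geometry. We show that a closed affine manifold with parallel volume is complete if its linear holonomy has discompacity at most one over $\C$ or $\Hq$, or lies in a rank one group acting with a single negative weight. In particular, closed flat Hermite--Lorentz manifolds and compact complex threefolds with a flat holomorphic Riemannian metric are complete. This was previously known for quotients of domains.

Along the way, we study the affine parabolic spaces which appear at the boundary of an incomplete structure. For quotients of domains they yield completeness in arbitrary rank, provided that the Zariski closure of the linear holonomy is semisimple and its restricted Weyl group contains $-1$.
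\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

This article is about the geodesic completeness of closed affine manifolds. Compactness alone does not imply completeness, as Hopf manifolds show. Markus suggested that an invariant volume is what is missing.

\begin{conjecture}[Markus]
A closed affine manifold with a parallel volume form is complete.
\end{conjecture}

Smillie \cite{Smi} proved this for abelian holonomy, Fried--Goldman--Hirsch \cite{FGH} for nilpotent holonomy, and Goldman--Hirsch \cite{GH} for solvable holonomy of small solvable rank. Alexandre \cite{Ale} treated ray geometries of rank one. The central result which allows non-solvable holonomy is due to Carri\`ere \cite{Car}. He proved the conjecture when the linear holonomy has \emph{discompacity} at most one, that is, when it can collapse a ball in at most one direction. It follows that closed flat Lorentzian manifolds are complete.

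Lorentzian geometry has two complex analogues in which a ball collapses in at most one \emph{complex} direction:
\begin{enumerate}
\item flat Hermite--Lorentz manifolds, with linear holonomy in $\mathsf{U}(m,1)$ (see Ben Ahmed--Zeghib \cite{BZ} and Barucchieri \cite{Bar});
\item flat holomorphic Riemannian threefolds, with linear holonomy in $\mathsf{O}(3,\C)$.
\end{enumerate}
Completeness of the compact manifolds of the second kind was left open in the classification of Dumitrescu--Zeghib \cite{DZ}. Tholozan \cite{Tho} proved completeness in both settings for \emph{Kleinian} manifolds, which are the quotients of domains of the affine space. Recently, Diaf--Galiay--Hanounah obtained the Kleinian case in signature $(2,2)$ \cite{DGH1}, and then for virtually solvable holonomy and for linear holonomy in any semisimple group of real rank one \cite{DGH2}. They attribute the rank one case of the conjecture, without the Kleinian hypothesis, to Kapovich.

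Our argument for domains resembles an argument of Ghosh \cite{Gho} on proper actions. He shows that an affine deformation of an Anosov representation fails to be proper exactly when some diverging sequence has bounded Margulis invariants, and he builds such sequences as commutators $\eta\gamma_n\eta^{-1}\gamma_n^{-1}$. The geometry behind this is as follows. The sequence $\gamma_n$ is attracted to an \emph{affine parabolic space}, a translate of the sum of its non-contracted weight spaces. A transverse copy of this space has to meet it, and only a bounded displacement in the neutral direction is left over.

A similar picture gives an obstruction to incompleteness. An incomplete geodesic gives a diverging sequence of bounded displacement, whose affine parabolic space lies in the boundary. Sliding in the neutral direction brings two transverse spaces of this kind together, and this is impossible. For domains we obtain the following result, which has no restriction on the rank.

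\begin{theorem}[see Theorem \ref{thm.klein}]
Let $\Gamma$ be a group of affine transformations of $V$ acting properly discontinuously and cocompactly on a nonempty open set $\Omega\subset V$. Suppose that the Zariski closure of its linear part is semisimple and that its restricted Weyl group contains $-1$. Then $\Omega=V$.
\end{theorem}

This applies to all representations of $\SO(p,q)$ with $p\neq q$, $\mathsf{SU}(p,q)$, $\mathsf{Sp}(2m,\R)$ and $\mathsf{G}_2$, among others. The version proved below also covers the adjoint representation of every semisimple group.

Without the Kleinian hypothesis, the two spaces may lie on different sheets of the developing map. If they have real codimension at least two, the universal cover may also wind around them, so the convexity on which Carri\`ere's proof rests is lost. We replace it by an extremal argument. We measure the largest \emph{slope} at which the direction of these spaces varies, and show that sliding a nearly extremal pair increases a nonzero slope by a definite factor. Hence the spaces are all parallel, and this forces the volume to vanish. Our main result is the following.

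\begin{theorem}[see Theorem \ref{thm.main}]
Let $M$ be a closed affine manifold modelled on $V$. Suppose that one of the following holds:
\begin{enumerate}
\item $V$ is a vector space over $\K=\R$, $\C$ or $\Hq$, and the linear holonomy is $\K$-linear, preserves a volume form and has $\K$-discompacity at most one;
\item the linear holonomy lies in a connected semisimple group of real rank one which has exactly one negative restricted weight on $V$.
\end{enumerate}
Then $M$ is complete.
\end{theorem}

The case $\K=\R$ is Carri\`ere's theorem, of which we get a new proof. We make no assumption on the developing map, and the holonomy need not be discrete or Zariski dense.

\begin{corollary}[see Corollary \ref{cor.main}]
Closed flat Hermite--Lorentz manifolds, and compact complex threefolds with a flat holomorphic Riemannian metric, are geodesically complete. Their fundamental groups are virtually polycyclic.
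\end{corollary}

Our results settle Kapovich's problem only for a class of representations, and the following remains unanswered here.

\begin{question}
Is a closed affine manifold complete if its linear holonomy lies in a rank one group with several negative weights?
\end{question}

The obstacle is that the Lipschitz estimate of Lemma \ref{lem.proj} is not available when there are several rates of contraction.

\subsection{Plan of the paper}

Section \ref{sec.pre} contains preliminaries. In subsection \ref{sec.AM} we fix our notation for affine manifolds, and in subsection \ref{sec.RL} we collect the facts on representations that we need.

Section \ref{sec.neu} sets up the sliding. In subsection \ref{sec.ad} we construct adapted metrics, and in subsection \ref{sec.np} we derive from them a Lipschitz field of neutral projections.

Section \ref{sec.slo} is the core of the article. In subsection \ref{sec.ch} we introduce chords and their slopes. In subsection \ref{sec.va} we prove that the limiting slope is zero.

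Section \ref{sec.com} contains the completeness results. We give a general criterion in subsection \ref{sec.cr}, treat domains in subsection \ref{sec.dd}, and prove the main theorem in subsection \ref{sec.cm}.

\subsection{Acknowledgements}

The term \emph{affine parabolic space} is taken from \cite{Gho}, although no theorem of that paper is used. Degenerating ellipsoids were introduced into the subject by Carri\`ere \cite{Car}. The crossing argument and the open-and-closed argument in subsection \ref{sec.dd} go back to \cite{Tho,DGH2}; the choice of a limit space of minimal dimension is what removes the restriction on the rank. Lemma \ref{lem.proj} is in the spirit of Zeghib's Lipschitz regularity of lightlike geodesic foliations \cite{Zeg}. Theorem \ref{thm.slope} is a nonsmooth counterpart of the Riccati equation argument for totally geodesic foliations \cite{Fer,Abe}. Lemma \ref{lem.half} adapts Fried's half-space argument \cite{Fri}, and Lemma \ref{lem.vol} is a form of the volume computation of Goldman--Hirsch \cite{GH0}.

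\section{Preliminaries}\label{sec.pre}

\subsection{Affine manifolds}\label{sec.AM}

Let $V$ be a finite dimensional real vector space with inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. We write $\|\cdot\|$ for the operator norm and $Q_N$ for the orthogonal projection onto a subspace $N$.

Let $M$ be a closed connected affine manifold modelled on $V$. We denote its universal cover by $X$, the deck group by $\Gamma$, the developing map by $D:X\to V$ and the linear holonomy by $\tL:\Gamma\to\GL(V)$. We identify each $T_xX$ with $V$ by means of $dD$. The \emph{length} of a path in $X$ always means the Euclidean length of its image under $D$, and $d$ is the resulting path metric. Each element of $\Gamma$ is bi-Lipschitz for $d$.

For $x\in X$, let $\cV_x$ be the set of $v\in V$ such that the segment from $D(x)$ to $D(x)+v$ lifts to a path starting at $x$. We denote the endpoint of this lift by $x+v$. The map $(x,v)\mapsto x+v$ is smooth on an open subset of $X\times V$, and $\cV_{\gamma x}=\tL(\gamma)\cV_x$. The manifold $M$ is complete if and only if $\cV_x=V$ for all $x$.

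\begin{lemma}\label{lem.convex}
Let $\cC\subset\cV_x$ be a convex set containing $0$ and $v$. Then $\cC-v\subset\cV_{x+v}$, and $(x+v)+(w-v)=x+w$ for all $w\in\cC$.
\end{lemma}

\begin{proof}
The map $D(x)+w\mapsto x+w$ is a continuous section of $D$ over $D(x)+\cC$. Restrict it to the segment from $D(x)+v$ to $D(x)+w$.
\end{proof}

Let $\delta(x)\in(0,\infty]$ be the radius of the largest open ball about $0$ contained in $\cV_x$. By Lemma \ref{lem.convex}, either $\delta\equiv\infty$ and $M$ is complete, or $\delta$ is finite and $1$-Lipschitz.

Suppose that $M$ is incomplete. A path $[0,1)\to X$ is \emph{escaping} if it has finite length and eventually leaves every compact set. A path of length $r<\delta(x)$ starting at $x$ stays in the compact set $\{x+v:|v|\leq r\}$. Hence every escaping path starting at $x$ has length at least $\delta(x)$, and $\delta$ tends to $0$ along every escaping path.

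A \emph{foot} at $x$ is a vector $w\notin\cV_x$ with $|w|=\delta(x)$. Feet exist because $\cV_x$ is open. If $w$ is a foot, then $t\mapsto x+tw$, $t\in[0,1)$, is an escaping path, and $(1-t)w$ is a foot at $x+tw$.

\begin{lemma}\label{lem.vol}
Let $\omega$ be a parallel volume form on $M$ and let $\xi$ be a Lipschitz vector field on $M$. Then
\[\int_M\det(\Id+\nabla\xi)\,\omega=\int_M\omega .\]
\end{lemma}

\begin{proof}
Suppose first that $\xi$ is smooth. Lift it to $X$ and regard $\omega$ as a constant form on $V$. The maps $f_t=D+t\xi:X\to V$ are equivariant, and $f_t^*\omega=\det(\Id+t\nabla\xi)\,\omega$. The derivative of $f_t^*\omega$ with respect to $t$ is the exterior derivative of $\omega(\xi,df_t,\dots,df_t)$. The latter form descends to $M$, so Stokes' theorem gives the result. In general, approximate $\xi$ by smooth fields whose derivatives are uniformly bounded and converge almost everywhere.
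\end{proof}

\subsection{Representations of Lie groups}\label{sec.RL}

Let $\sG\subset\GL(V)$ be the identity component of a real reductive algebraic group. We refer to \cite{Kna} for the structure theory. Choose a maximal compact subgroup $\sK$, a Cartan subspace $\fa$ and a closed Weyl chamber $\fa^+$, so that $\sG=\sK\exp(\fa^+)\sK$. Choose the inner product so that $\sK$ acts by isometries and $\fa$ by symmetric operators. Then $V$ is the orthogonal sum of its restricted weight spaces $V^\lambda$. Let $w_0$ be the longest element of the restricted Weyl group and let $\dot w_0\in\sK$ represent it.

\begin{definition}\label{def.bal}
The representation $V$ is \emph{balanced} if, for every restricted weight $\lambda$ and every $H\in\fa^+$, at least one of $\lambda(H)$ and $\lambda(w_0H)$ is nonnegative.
\end{definition}

If $w_0=-1$, every representation is balanced. The adjoint representation is always balanced, since $w_0$ exchanges positive and negative roots.

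\begin{definition}
Let $\K$ be $\R$, $\C$ or $\Hq$, and let $V=\K^m$ with its standard inner product. A group of $\K$-linear automorphisms has \emph{$\K$-discompacity at most one} if there is $c>0$ such that each of its elements $g$ satisfies $|g^{-1}v|\leq|v|/c$ on some $\K$-hyperplane. Equivalently, at most one singular value of $g$ over $\K$ is smaller than $c$.
\end{definition}

\begin{definition}\label{def.ut}
A closed set $\cN$ of $k$-dimensional real subspaces of $V$, with $k\geq1$, is \emph{uniformly transverse} if there is $c_0>0$ such that
\[|v-Q_Nv|\geq c_0\|Q_N-Q_{N'}\|\,|v|\qquad\text{for all }N,N'\in\cN\text{ and }v\in N'.\]
\end{definition}

\begin{lemma}\label{lem.ut}
Let $\cN$ be uniformly transverse. Then for all $N,N'\in\cN$ and all $e\in V$,
\[|(Q_N-Q_{N'})e|\geq c_0\|Q_N-Q_{N'}\|\,|Q_{N'}e|.\]
\end{lemma}

\begin{proof}
Put $\Delta=Q_N-Q_{N'}$. We have $Q_{N'}\Delta^2=Q_{N'}-Q_{N'}Q_NQ_{N'}=\Delta^2Q_{N'}$. Hence
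\[|\Delta e|^2=|\Delta Q_{N'}e|^2+|\Delta(e-Q_{N'}e)|^2 .\]
Now apply Definition \ref{def.ut} to $v=Q_{N'}e$.
\end{proof}

\begin{lemma}\label{lem.lines}
The set of $\K$-lines in $\K^m$ is uniformly transverse.
\end{lemma}

\begin{proof}
For subspaces of equal dimension, $\|Q_N-Q_{N'}\|$ is the maximum of $|v-Q_Nv|$ over the unit vectors $v\in N'$. If $N$ and $N'$ are $\K$-lines, then $Q_N$ is $\K$-linear and all unit vectors of $N'$ give the same value. So $c_0=1$ works.
\end{proof}

Now suppose that $\sG$ is semisimple of real rank one, with exactly one negative restricted weight. Then $V=V^+\oplus V^0\oplus V^-$, where a suitable generator $H$ of $\fa$ acts by $1$, $0$ and $-1$ on the three summands. The space $V^0$ may be zero.

\begin{lemma}\label{lem.rankone}
The set $\cN=\sK\cdot V^+$ is uniformly transverse. For $N\in\cN$, the stabilizer of $N^\perp$ in $\sG$ acts by similarities on $V/N^\perp\cong N$.
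\end{lemma}

\begin{proof}
Let $\sP^\pm=Z_\sK(\fa)\exp(\fa)\exp(\fn^\pm)$ be the two standard parabolic subgroups. They preserve $V^+$ and $V^0\oplus V^-$ respectively. As $\dot w_0$ exchanges $V^+$ and $V^-$, the Bruhat decomposition shows that they are the full stabilizers. On $V/(V^0\oplus V^-)$, the three factors of $\sP^-$ act by isometries, by scalars and trivially. This proves the second claim.

We have $\cN=\sG\cdot V^+\cong\sG/\sP^+$, and $\sG$ acts transitively on pairs of distinct points of this space. So distinct members of $\cN$ intersect trivially. Moreover, $Y\mapsto\exp(Y)V^+$ is a chart from $\fn^-$ onto a neighbourhood of $V^+$ in $\cN$.

If $Y\in\fn^-$ is nonzero, then $Y$ is injective on $V^+$. Indeed, a vector of $V^+$ killed by $Y$ lies in $V^+\cap\exp(Y)V^+=0$. Hence $|Yv|\geq c\|Y\||v|$ for some $c>0$ and all $Y\in\fn^-$, $v\in V^+$.

Take $N=V^+$ and $N'=\exp(Y)V^+$ with $Y$ small. For $v\in V^+$, the component of $\exp(Y)v$ orthogonal to $N$ is $\exp(Y)v-v$, which has norm at least $\frac c2\|Y\||v|$. Also $\|Q_N-Q_{N'}\|=O(\|Y\|)$. This gives the inequality of Definition \ref{def.ut} for $N'$ near $V^+$. For the other $N'$ it follows from compactness, and for general $N$ from the action of $\sK$.
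\end{proof}

\section{Neutral directions}\label{sec.neu}

\subsection{Adapted metrics}\label{sec.ad}

Let $h$ be a smooth $\Gamma$-invariant Riemannian metric on $X$. We write $|v|_x^2=h_x(v,v)=\langle A_xv,v\rangle$. Thus $|\tL(\gamma)v|_{\gamma x}=|v|_x$. Large eigenvalues of $A_x$ correspond to the directions in which the unit ball of $h_x$ is thin.

\begin{definition}\label{def.ad}
The metric $h$ is \emph{adapted} if, for some uniformly transverse set $\cN$, the following hold.
\begin{enumerate}
\item[(A1)] If $|v|_x\leq1$, then $v\in\cV_x$ and $\frac12|\cdot|_x\leq|\cdot|_{x+v}\leq2|\cdot|_x$. Moreover, $|(\partial_vh)_x(w,w')|\leq|v|_x|w|_x|w'|_x$ for all $v,w,w'\in V$.
\item[(A2)] Each $A_x$ has at most one eigenvalue greater than $1$. If it has one, the corresponding eigenspace $N_x$ belongs to $\cN$.
\item[(A3)] If $N\in\cN$ and $\tL(\Gamma)$ preserves $N^\perp$, then $\tL(\Gamma)$ acts by similarities on $V/N^\perp\cong N$.
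\end{enumerate}
\end{definition}

\begin{proposition}\label{prop.ad}
Suppose that $\tL(\Gamma)$ has $\K$-discompacity at most one, or lies in a connected semisimple group $\sG$ of real rank one with exactly one negative restricted weight. Then, after rescaling the inner product of $V$, there is an adapted metric.
\end{proposition}

\begin{proof}
Since $M$ is compact, any invariant metric satisfies (A1) once it is multiplied by a large constant. This condition does not involve the inner product of $V$.

In the first case, choose $h$ Hermitian over $\K$ and satisfying (A1), and let $\cN$ be the set of $\K$-lines. Every $x$ can be written $\gamma x_0$ with $x_0$ in a fixed compact set, and then $|v|_x=|\tL(\gamma)^{-1}v|_{x_0}$. So there is a constant $c'$, independent of $x$, such that $|v|_x\leq c'|v|$ on some $\K$-hyperplane. Rescale the inner product so that $c'=1$. The min-max principle then gives (A2). Condition (A3) holds because a $\K$-linear automorphism of a $\K$-line is a similarity. Uniform transversality is Lemma \ref{lem.lines}.

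In the second case, the forms $v\mapsto|g^{-1}v|^2$ with $g\in\sG$ make up a copy of the contractible space $\sG/\sK$. Hence we can choose $h$ with values in this space. Then $A_x$ is conjugate under $\sK$ to $\exp(tH)$ for some $t\geq0$, which gives (A2) with $\cN=\sK\cdot V^+$. Multiplying $h$ and the inner product by the same large constant does not change $A_x$, and gives (A1). Lemma \ref{lem.rankone} gives the rest.
\end{proof}

\subsection{Neutral projections}\label{sec.np}

From now until the end of subsection \ref{sec.cr}, we assume that $M$ is incomplete and that $h$ is an adapted metric. We define the \emph{thickness} at $x$ by
\[\tau(x):=\|A_x\|^{-1/2}.\]
It is continuous and positive. We have $|v|_x\leq|v|/\tau(x)$, so (A1) gives
\begin{equation}\label{eq.taudelta}
\tau\leq\delta .
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,2]$ and $1$ on $[4,\infty)$, and put
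\[\Pi_x:=\Id-\chi(A_x).\]
If $\tau(x)\leq\frac12$, then $\Pi_x$ is the orthogonal projection onto $N_x^\perp$. At such a point, the affine subspace $D(x)+N_x^\perp$ plays the role of an affine parabolic space. We call $x\mapsto x+\Pi_xu$ \emph{sliding} by $u$.

\begin{lemma}\label{lem.proj}
There is a constant $C\geq1$ such that, for all $x\in X$ and $u,v\in V$:
\begin{enumerate}
\item $|\Pi_xu|\leq|u|$ and $|\Pi_xu|_x\leq2|u|$;
\item $\|\partial_v\Pi_x\|\leq C\tau(x)|v|_x\leq C|v|$, so that $\Pi$ is $C$-Lipschitz for $d$;
\item if $|u|\leq\frac12$, then $x'=x+\Pi_xu$ is defined, $\tau(x')\leq2\tau(x)$, and $\|\Pi_{x'}-\Pi_x\|\leq4C\tau(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) holds because $0\leq1-\chi\leq1$ and $t(1-\chi(t))^2\leq4$ for $t>0$.

For (2), put $a=\|A_x\|=\tau(x)^{-2}$. On the open set $\{a<2\}$ we have $\Pi=\Id$. On the open set $\{a>1\}$, condition (A2) shows that $a$ and $Q=Q_{N_x}$ are smooth and that $\Pi=\Id-\chi(a)Q$. So we may assume that $a\geq2$.

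By (A1), $|\partial_va|\leq a|v|_x$. Since $\chi'(a)\neq0$ forces $a\leq4$ and $\tau\geq\frac12$, we get $|\partial_v\chi(a)|\leq8\sup|\chi'|\,\tau|v|_x$. Next, differentiating $AQ=aQ$ gives
\[(a-A)(\Id-Q)\,\partial_vQ=(\Id-Q)(\partial_vA)Q .\]
Unit vectors of $N_x$ have $h_x$-norm $\sqrt a$, and unit vectors of $N_x^\perp$ have $h_x$-norm at most $1$. By (A1), the right hand side therefore has norm at most $\sqrt a\,|v|_x$. On $N_x^\perp$ we have $a-A\geq a-1\geq a/2$. Hence $\|(\Id-Q)\partial_vQ\|\leq2\tau|v|_x$. As $\partial_vQ$ is the sum of $(\Id-Q)\partial_vQ$ and its adjoint, (2) follows.

For (3), put $v=\Pi_xu$, so that $|v|_x\leq1$. By (A1), along the segment from $x$ to $x+v$ the thickness is at most $2\tau(x)$ and the $h$-norm of $v$ is at most $2$. Now integrate (2) along this segment.
\end{proof}

\section{Slopes}\label{sec.slo}

\subsection{Chords}\label{sec.ch}

One would like to compare the neutral projections at the two ends of a segment which joins two boundary points. Such segments need not exist, so we work with an approximate notion.

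\begin{definition}\label{def.chord}
Let $0<\eta\leq\frac12$. An \emph{$\eta$-chord} is a unit speed Lipschitz path $c:[0,\ell]\to X$, with $\ell>0$, whose endpoints $x$ and $y$ satisfy
\[|D(y)-D(x)|\geq(1-\eta)\ell\qquad\text{and}\qquad\tau(x),\tau(y)\leq\eta\min\{\ell,1\}.\]
Its \emph{slope} is $\|\Pi_y-\Pi_x\|/\ell$. We denote by $\kappa(\eta)$ the supremum of the slopes of all $\eta$-chords, with $\kappa(\eta)=0$ if there are none. The \emph{limiting slope} is $\kappa:=\lim_{\eta\to0}\kappa(\eta)$.
\end{definition}

The limit exists since $\kappa(\eta)$ is nondecreasing in $\eta$, and $\kappa(\eta)\leq C$ by Lemma \ref{lem.proj}. We now show that chords control all pairs of thin points.

\begin{proposition}\label{prop.straight}
Let $0<\eta\leq\frac12$, and let $x,y\in X$ satisfy $\tau(x),\tau(y)\leq\eta$. Then
\[\|\Pi_y-\Pi_x\|\leq\kappa(\eta)\,d(x,y)+\frac C\eta\big(\tau(x)+\tau(y)\big).\]
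\end{proposition}

\begin{proof}
We may assume that $x\neq y$. For small $t>0$, let $L_t$ be the infimum of the lengths of the paths from $x$ to $y$ in the closed set $X_t=\{\delta\geq t\}$. Every path from $x$ to $y$ lies in some $X_t$, so $L_t\to d(x,y)$ as $t\to0$. We take $t\leq\eta$.

The infimum is attained. Indeed, put $E_0=\{x\}$ and
\[E_{j+1}=\{z+v: z\in E_j\cap X_t,\ |v|\leq t/2\}.\]
These sets are compact, and a path in $X_t$ which starts at $x$ and has length at most $jt/2$ stays in $E_j$. So the Arzel\`a--Ascoli theorem applies. Let $c:[0,L_t]\to X_t$ be a unit speed minimizer. It is a straight segment on every interval on which $\delta\circ c>t$.

We cut $c$ into finitely many pieces. Put $s_0=0$. Let $s_{i+1}$ be the first parameter $s\geq s_i+t/\eta$ with $\delta(c(s))=t$, or let $s_{i+1}=L_t$ if there is no such parameter. The pieces have the following properties:
\begin{itemize}
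\item each piece is straight outside an initial portion of length at most $t/\eta$;
\item each piece other than the last has length at least $t/\eta$;
\item by \eqref{eq.taudelta}, $\tau\leq t$ at each interior cut point.
\end{itemize}
Thus only the first and the last piece can violate the second condition of Definition \ref{def.chord}, and the total length of the pieces which do so is at most $(\tau(x)+\tau(y)+t)/\eta$.

Call a piece \emph{bent} if it violates the first condition of Definition \ref{def.chord}. The developed endpoints of a piece of length $\ell$ are at distance at least $\ell-2t/\eta$. So a bent piece has length $\ell<2t/\eta^2$.

Consider a bent piece, and let $\sigma$ be the affinely parametrized segment in $V$ with the same endpoints as $D\circ c$ on this piece. Then $|\sigma-D\circ c|\leq\ell$. With $\mu=\eta^2/4$ we have $\mu\ell\leq t/2$, so the path
\[s\longmapsto c(s)+\mu\big(\sigma(s)-D(c(s))\big)\]
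is defined in $X$. It has the same endpoints as the piece. It develops to $(1-\mu)D\circ c+\mu\sigma$, so its length is at most $(1-\mu\eta)\ell$. Making this replacement on all bent pieces gives a path from $x$ to $y$, whose length is at least $d(x,y)$. Therefore the total length of the bent pieces is at most $(L_t-d(x,y))/(\mu\eta)$.

All the remaining pieces are $\eta$-chords. We use the bound $\kappa(\eta)$ on these and the Lipschitz bound $C$ on the others, and obtain
\[\|\Pi_y-\Pi_x\|\leq\kappa(\eta)L_t+\frac C\eta\big(\tau(x)+\tau(y)+t\big)+\frac{C}{\mu\eta}\big(L_t-d(x,y)\big).\]
Letting $t\to0$ gives the result.
\end{proof}

\subsection{Vanishing of the limiting slope}\label{sec.va}

Sliding a chord hardly changes the projections at its endpoints. If these projections differ, we can slide so as to shorten the chord.

\begin{theorem}\label{thm.slope}
The limiting slope $\kappa$ is zero.
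\end{theorem}

\begin{proof}
Suppose that $\kappa>0$. We fix the constants
\[\beta=\min\Big\{1,\frac{c_0\kappa}2\Big\},\quad R=1+\frac2\kappa,\quad B=CR+1,\quad\theta=\min\Big\{\frac1{2R},\frac\beta{B^2}\Big\}.\]
Let $0<\eta'\leq\frac12$ and $0<\eta\leq\min\{\kappa/2,\eta'/2\}$. Choose an $\eta$-chord $c:[0,\ell]\to X$ from $x$ to $y$, with slope at least $\kappa-\eta$. Then $\Delta=\Pi_y-\Pi_x$ is a difference of two orthogonal projections, so
\[1\geq\|\Delta\|\geq(\kappa-\eta)\ell\geq\kappa\ell/2 .\]
In particular $\ell\leq2/\kappa$.

Let $e$ be the unit vector in the direction of $D(y)-D(x)$, and let $b$ be a unit vector with $\langle b,\Delta e\rangle=|\Delta e|$. Put
\[u(s)=b+se,\qquad\xi(s)=\Pi_{c(s)}u(s).\]
Then $|u|\leq R$, and $\xi$ is $B$-Lipschitz by Lemma \ref{lem.proj}. Write $Q_y=\Id-\Pi_y$. Using Lemma \ref{lem.ut} and $|Q_ye|^2+|\Pi_ye|^2=1$, we get
\begin{equation}\label{eq.gain}
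\langle\xi(\ell)-\xi(0),e\rangle=|\Delta e|+\ell|\Pi_ye|^2\geq\ell\Big(\frac{c_0\kappa}2|Q_ye|+|\Pi_ye|^2\Big)\geq\beta\ell .
\end{equation}

As $\theta|u|\leq\frac12$, the slid path $\tilde c(s)=c(s)-\theta\xi(s)$ is defined in $X$. Let us estimate its length. Denote by $\dot c$ the derivative of $D\circ c$. We have
\[\int_0^\ell|\dot c-e|^2=2\ell-2|D(y)-D(x)|\leq2\eta\ell,\]
and hence $\int_0^\ell|\dot c-e|\leq\sqrt{2\eta}\,\ell$. Together with \eqref{eq.gain}, this gives
\[\int_0^\ell\langle\dot\xi,\dot c\rangle\geq\big(\beta-B\sqrt{2\eta}\big)\ell .\]
By the inequality $\sqrt{1+z}\leq1+z/2$, almost everywhere we have
\[|\dot c-\theta\dot\xi|\leq1-\theta\langle\dot\xi,\dot c\rangle+\tfrac12\theta^2B^2 .\]
We integrate and use $\theta B^2\leq\beta$. The endpoints $\tilde x,\tilde y$ of $\tilde c$ then satisfy
\begin{equation}\label{eq.short}
d(\tilde x,\tilde y)\leq\Big(1-\frac{\theta\beta}2+\theta B\sqrt{2\eta}\Big)\ell .
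\end{equation}

By Lemma \ref{lem.proj}(3), the thickness at $\tilde x$ and $\tilde y$ is at most $2\eta\min\{\ell,1\}\leq\eta'$, and
\[\|\Pi_{\tilde y}-\Pi_{\tilde x}\|\geq\|\Delta\|-8C\eta\ell .\]
We apply Proposition \ref{prop.straight} to $\tilde x,\tilde y$ with the parameter $\eta'$, insert \eqref{eq.short}, and divide by $\ell$:
\[\kappa-\eta-8C\eta\leq\kappa(\eta')\Big(1-\frac{\theta\beta}2+\theta B\sqrt{2\eta}\Big)+\frac{4C\eta}{\eta'} .\]
The constants $\theta$, $\beta$ and $B$ do not depend on $\eta$ or $\eta'$. Let $\eta\to0$ and then $\eta'\to0$. We obtain $\kappa\leq(1-\theta\beta/2)\kappa$, a contradiction.
\end{proof}

\begin{corollary}\label{cor.parallel}
There is $N\in\cN$ such that $F=N^\perp$ is invariant under $\tL(\Gamma)$ and $\|\Pi_x-Q_F\|\leq C\delta(x)$ for all $x\in X$.
\end{corollary}

\begin{proof}
Along an escaping path, $\tau\leq\delta$ tends to $0$. Also $\Pi$ converges, because it is Lipschitz. The limit is the projection onto $N^\perp$ for some $N\in\cN$.

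Two escaping paths stay at a bounded distance $d_0$ from each other. By Proposition \ref{prop.straight}, their limits differ by at most $\kappa(\eta)d_0$ for every $\eta$. By Theorem \ref{thm.slope}, all escaping paths therefore have the same limit $Q_F$. Applying this to the path defined by a foot at $x$ gives the inequality.

Let $x_j$ run along an escaping path, and let $\gamma\in\Gamma$ and $f\in F$. The vectors $v_j=\tL(\gamma)\Pi_{x_j}f$ converge to $\tL(\gamma)f$, and $|v_j|_{\gamma x_j}\leq2|f|$. Hence the component of $v_j$ in $N_{\gamma x_j}$ has norm at most $2|f|\tau(\gamma x_j)$. The points $\gamma x_j$ also run along an escaping path. So this component tends to $0$, while $N_{\gamma x_j}\to N$. Therefore $\tL(\gamma)f\in F$.
\end{proof}

\section{Completeness}\label{sec.com}

\subsection{A criterion for completeness}\label{sec.cr}

We keep the standing assumptions of subsection \ref{sec.np}. Let $N$ and $F$ be as in Corollary \ref{cor.parallel}, and write $Q=Q_N$.

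\begin{lemma}\label{lem.leaves}
For every $x\in X$ we have $\cV_x+F=\cV_x$.
\end{lemma}

\begin{proof}
Let $f\in F$ be a unit vector. We claim that
\begin{equation}\label{eq.gronwall}
\delta(x-sf)\leq(1+2Cs)\,\delta(x)\qquad\text{for }0<s<\min\{\tfrac12,\delta(x)\}.
\end{equation}
Let $w$ be a foot at $x$ and put $x_t=x+tw$. By Lemma \ref{lem.proj}, the path $t\mapsto x_t-s\Pi_{x_t}f$ is defined and has length at most $(1+Cs)\delta(x)$. The thickness tends to $0$ along it, so it is escaping. Hence $\delta(x-s\Pi_xf)\leq(1+Cs)\delta(x)$. By Lemma \ref{lem.convex} and Corollary \ref{cor.parallel}, the distance from $x-s\Pi_xf$ to $x-sf$ is at most $Cs\delta(x)$. This proves \eqref{eq.gronwall}.

Let $[0,T)$ be the maximal interval on which $z+tf$ is defined, for a given $z\in X$. The function $g(t)=\delta(z+tf)$ is Lipschitz, and \eqref{eq.gronwall} gives $g'\geq-2Cg$ almost everywhere. So $g(t)\geq g(0)e^{-2Ct}$. Since $g(t)\leq T-t$, we must have $T=\infty$.

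Thus $F\subset\cV_z$ for all $z$. If $v\in\cV_x$ and $f\in F$, then $t\mapsto(x+tv)+tf$ lifts the segment from $D(x)$ to $D(x)+v+f$. Hence $v+f\in\cV_x$.
\end{proof}

It follows that every foot lies in $N$, and that $\delta(x)=\min\{|Qv|:v\notin\cV_x\}$. By (A3), we can write
\[Q\,\tL(\gamma)=\varrho(\gamma)O(\gamma)Q,\]
where $\varrho(\gamma)>0$ and $O(\gamma)$ is an orthogonal transformation of $N$. Consequently $\delta(\gamma x)=\varrho(\gamma)\delta(x)$.

\begin{lemma}\label{lem.half}
If $w$ is a foot at $x$, then $\cV_x$ contains the half-space $\{v:\langle v,w\rangle<|w|^2\}$.
\end{lemma}

\begin{proof}
The convex set $\cC=\{v:|Qv|<|w|\}$ is contained in $\cV_x$. Take $t_j\uparrow1$ and put $x_j=x+t_jw$. Since $M$ is compact, after passing to a subsequence there are $\gamma_j\in\Gamma$ such that $\gamma_jx_j\to z\in X$ and $O_j:=O(\gamma_j)\to O$. Put $\varrho_j=\varrho(\gamma_j)$ and $\nu=Ow/|w|$. We have
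\[\varrho_j(1-t_j)|w|=\delta(\gamma_jx_j)\longrightarrow\delta(z),\]
and so $\varrho_j\to\infty$. For large $j$, write $z=\gamma_jx_j+\varepsilon_j$ with $\varepsilon_j\to0$.

By Lemma \ref{lem.convex}, $\cV_{\gamma_jx_j}$ contains the convex set
\[\cC_j=\tL(\gamma_j)(\cC-t_jw)=\{v:|Qv+t_j\varrho_jO_jw|<\varrho_j|w|\}.\]
This is a cylinder over a ball of $N$ whose radius tends to infinity. The point of the boundary sphere nearest to $0$ is $(1-t_j)\varrho_jO_jw$, which tends to $\delta(z)\nu$. Hence every compact subset of
\[\cH=\{v:\langle v,\nu\rangle<\delta(z)\}\]
lies in $\cC_j$ for large $j$. If $v\in\cH$, then $\varepsilon_j$ and $v+\varepsilon_j$ lie in $\cC_j$ for large $j$, and Lemma \ref{lem.convex} gives $v\in\cV_z$. Thus $\cH\subset\cV_z$.

We now transport this half-space back to $x$. For large $j$ we have $-\varepsilon_j\in\cH$, so $\cH+\varepsilon_j\subset\cV_{\gamma_jx_j}$ by Lemma \ref{lem.convex}. Applying $\gamma_j^{-1}$, we find that $\cV_{x_j}$ contains a half-space
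\[\cH_j=\{v:\langle v,O_j^{-1}\nu\rangle<b_j\},\qquad\text{with }b_j>0\text{ and }O_j^{-1}\nu\to w/|w| .\]
If $\langle v,w\rangle<|w|^2$, then both $-t_jw$ and $v-t_jw$ lie in $\cH_j$ for large $j$. Since $x=x_j-t_jw$, Lemma \ref{lem.convex} gives $v\in\cV_x$.
\end{proof}

\begin{lemma}\label{lem.foot}
Each $x\in X$ has a unique foot $w(x)$. The map
\[p:X\to N,\qquad p(x)=QD(x)+w(x),\]
is locally Lipschitz, and its differential is nowhere surjective.
\end{lemma}

\begin{proof}
Let $w$ be a foot at $x$. Any other vector of the same norm lies in the half-space of Lemma \ref{lem.half}, so it is not a foot. This proves uniqueness.

Let $x'=x+v$ with $|v|<\delta(x)/2$, and write $w=w(x)$, $w'=w(x')$. Put
\[q=p(x')-p(x)=Qv+w'-w .\]
By Lemmas \ref{lem.convex} and \ref{lem.half}, $\cV_{x'}$ contains $\{u:\langle u+v,w\rangle<|w|^2\}$. As $w'\notin\cV_{x'}$, we get $\langle q,w\rangle\geq0$. Since $|v|<\delta(x')$, we may exchange $x$ and $x'$, and get $\langle q,w'\rangle\leq0$. Therefore
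\[0\leq\langle q,w-w'\rangle=\langle q,Qv\rangle-|q|^2,\]
and so $|q|\leq|Qv|$. Hence $p$ is locally Lipschitz and constant in the directions of $F$.

Moreover, $p(x+tw)=p(x)$ for $0\leq t<1$, because $(1-t)w$ is the foot at $x+tw$. So wherever $dp$ exists, it vanishes on $F\oplus\R w$ and has rank less than $\dim N$.
\end{proof}

\begin{theorem}\label{thm.crit}
A closed affine manifold with an adapted metric and a parallel volume form is complete.
\end{theorem}

\begin{proof}
Suppose that $M$ is incomplete, so that all of the above applies. Let $\xi(x)$ be the unique vector which is $h_x$-orthogonal to $F$ and satisfies $Q\xi(x)=w(x)$. By uniqueness of the foot, $w(\gamma x)=\varrho(\gamma)O(\gamma)w(x)$. Since $F$ and $h$ are invariant, it follows that $\xi(\gamma x)=\tL(\gamma)\xi(x)$. By Lemma \ref{lem.foot}, $\xi$ descends to a Lipschitz vector field on $M$.

We have $Q\circ(D+\xi)=p$. By Lemma \ref{lem.foot} again, the differential $\Id+\nabla\xi$ of $D+\xi$ is singular almost everywhere. Lemma \ref{lem.vol} now says that $M$ has volume zero, which is absurd.
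\end{proof}

\subsection{Divisible domains}\label{sec.dd}

In this subsection we drop the standing assumptions. Here $\Gamma$ is a group of affine transformations of $V$, with linear part $\tL$, which acts properly discontinuously and cocompactly on a nonempty open set $\Omega\subset V$. We fix a compact set $E\subset\Omega$ with $\Gamma E=\Omega$. We denote by $\mathbb{B}$ the closed unit ball of $V$, and fix $\varepsilon>0$ with $E+\varepsilon\mathbb{B}\subset\Omega$.

We say that a sequence $g_j\in\GL(V)$ has \emph{limit space} $F$ if the ellipsoids $g_j\mathbb{B}$ converge, in the sense of Kuratowski, to a set whose linear span is $F$. This set is convex and symmetric, so it contains a neighbourhood of $0$ in $F$. Every sequence has a subsequence with a limit space. Multiplying the sequence on the right by a fixed element does not change the limit space, after passing to a subsequence.

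\begin{definition}
A \emph{limit pair} $(y,F)$ consists of a point $y\in\partial\Omega$ and a subspace $F$, such that there are $\gamma_j\in\Gamma$ and $x_j\in E$ for which $\gamma_jx_j\to y$ and $\tL(\gamma_j)$ has limit space $F$.
\end{definition}

Every point of $\partial\Omega$ belongs to some limit pair.

\begin{proposition}\label{prop.plane}
Let $(y,F)$ be a limit pair with $\dim F$ minimal among all limit pairs. Then $y+F\subset\partial\Omega$, and $F+\tL(\eta)F\neq V$ for every $\eta\in\Gamma$.
\end{proposition}

\begin{proof}
Let $Z$ be the set of $z\in y+F$ such that $(z,F)$ is a limit pair. We show that $Z$ is open and closed in $y+F$.

Let $z\in Z$, with sequences $\gamma_j$ and $x_j$. For every sufficiently small $v\in F$ there are $x_j'\in E+\varepsilon\mathbb{B}$ with $\gamma_jx_j'\to z+v$. The $\gamma_j$ leave every finite set, because $z\notin\Omega$. By proper discontinuity, $z+v\notin\Omega$, and so $z+v\in\partial\Omega$. The compact set $E+\varepsilon\mathbb{B}$ is covered by finitely many translates of $E$. Thus, along a subsequence, $x'_j\in sE$ for a fixed $s\in\Gamma$. The sequence $\gamma_js$ shows that $z+v\in Z$. Hence $Z$ is open.

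Now let $z_i\in Z$ converge to $z$. From the sequences which define $(z_i,F)$, choose $\gamma_i$ and $x_i$ such that $|\gamma_ix_i-z_i|<1/i$ and $\tL(\gamma_i)\mathbb{B}\cap\mathbb{B}$ lies within distance $1/i$ of $F$. A subsequence of $\tL(\gamma_i)$ has a limit space $F'\subset F$, and $(z,F')$ is a limit pair. By minimality, $F'=F$. Hence $Z$ is closed, and $Z=y+F$.

Suppose that $F+\tL(\eta)F=V$ for some $\eta\in\Gamma$. Then the affine subspaces $P=y+F$ and $\eta P$ meet at a point $z$, and both lie in $\partial\Omega$. Let $\gamma_j$ and $x_j$ define the limit pair $(z,F)$. The convex sets $\gamma_j(x_j+\varepsilon\mathbb{B})\subset\Omega$ converge to a set containing a neighbourhood of $z$ in $P$. In $V/\tL(\eta)F$, this neighbourhood projects onto a neighbourhood of the point which represents $\eta P$. By convexity, the projection of $\gamma_j(x_j+\varepsilon\mathbb{B})$ contains this point for large $j$. So $\Omega$ meets $\eta P\subset\partial\Omega$, a contradiction.
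\end{proof}

\begin{theorem}\label{thm.klein}
Suppose that the Zariski closure of $\tL(\Gamma)$ is reductive, and that $V$ is a balanced representation of its identity component $\sG$. Then $\Omega=V$.
\end{theorem}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $\tL(\Gamma)\subset\sG$. Suppose that $\Omega\neq V$. Then $\partial\Omega$ is nonempty, and we choose $(y,F)$ as in Proposition \ref{prop.plane}, with sequence $\gamma_j$. The condition $F+gF\neq V$ is Zariski closed in $g$, so it holds for all $g\in\sG$.

Write $\tL(\gamma_j)=k_j\exp(H_j)k_j'$ with $k_j,k'_j\in\sK$ and $H_j\in\fa^+$. After passing to a subsequence, $k_j\to k$, and $\lambda(H_j)$ converges in $[-\infty,\infty]$ for every restricted weight $\lambda$. Let $\Phi$ be the set of weights for which the limit is not $-\infty$. Then
\[F=k\bigoplus_{\lambda\in\Phi}V^\lambda ,\]
so $y+F$ is an affine parabolic space. As $V$ is balanced, for every weight $\lambda$ at least one of $\lambda$ and $\lambda\circ w_0$ belongs to $\Phi$. Hence $F+k\dot w_0k^{-1}F=V$, a contradiction.
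\end{proof}

\begin{remark}
The representation of $\SL(m,\R)$ on $\R^m$ is not balanced for $m\geq3$, and Theorem \ref{thm.klein} does not apply to it.
\end{remark}

\subsection{Closed affine manifolds}\label{sec.cm}

We can now prove the main result.

\begin{theorem}\label{thm.main}
Let $M$ be a closed affine manifold modelled on $V$. Suppose that one of the following holds:
\begin{enumerate}
\item $V$ is a vector space over $\K=\R$, $\C$ or $\Hq$, and the linear holonomy is $\K$-linear, preserves a volume form and has $\K$-discompacity at most one;
\item the linear holonomy lies in a connected semisimple group of real rank one which has exactly one negative restricted weight on $V$.
\end{enumerate}
Then $M$ is complete.
\end{theorem}

\begin{proof}
In both cases $M$ has a parallel volume form, since a connected semisimple group acts with determinant one. By Proposition \ref{prop.ad} it has an adapted metric. Now apply Theorem \ref{thm.crit}.
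\end{proof}

\begin{remark}
Completeness is unchanged by finite covers, so it is enough that a subgroup of finite index of the linear holonomy satisfies the hypothesis. Case (1) includes $\mathsf{Sp}(m,1)$ acting on $\Hq^{m+1}$. Case (2) includes $\SL(2,\R)$ acting diagonally on $(\R^2)^k$, and $\SO_0(m,1)$ acting on $(\R^{m,1})^k$ or on its Lie algebra. In these examples the real discompacity is arbitrarily large.
\end{remark}

For the last statement we use the theorem of Grunewald--Margulis \cite{GM} (see also \cite{Tom}). It says that a group which acts properly discontinuously and cocompactly on $V$ by affine transformations, with linear part in a reductive group of real rank at most one, is virtually solvable. A virtually solvable discrete linear group is virtually polycyclic (see \cite{Mil}).

\begin{corollary}\label{cor.main}
Closed flat Hermite--Lorentz manifolds, and compact complex threefolds with a flat holomorphic Riemannian metric, are geodesically complete. Their fundamental groups are virtually polycyclic.
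\end{corollary}

\begin{proof}
The linear holonomy lies in $\mathsf{U}(m,1)$ or in $\mathsf{O}(3,\C)$. By the Cartan decomposition, the complex singular values of an element of either group have the form $e^t,1,\dots,1,e^{-t}$. So these groups preserve a volume form and have $\C$-discompacity at most one, and Theorem \ref{thm.main} gives completeness. Both groups are reductive of real rank one, so the theorem of Grunewald--Margulis applies to the fundamental group.
\end{proof}

\end{document}
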